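\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\hCC}{\widehat{\mathbb{C}}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ann}{\mathbb{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

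\begin{document}
\title{\scshape How often does Newton's method converge?\\ Smale's area problem and random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A_d$ be the infimum, over monic polynomials of degree $d$ with coefficients of modulus at most $1$, of the proportion of points in the disk of radius $2$ from which Newton's method converges to a root. Smale asked in 1985 for the size of $A_d$, and Friedman proved that $A_d\geq d^{-cd^2\log d}$. We show that $A_d$ does not decay at all: its limit points lie in the interval $[\frac{3}{8\log 2},\frac34)$, where $\frac{3}{8\log 2}=0.541\ldots$ A positive lower bound persists on the disk of radius $R$ exactly when $R>1$.

We also prove that failure is typical. With probability tending to one, the Newton map of a polynomial drawn at random from Smale's class has at least $c_nd$ attracting cycles of any given period $n\geq2$, and their basins cover a definite proportion of the initial conditions outside the unit disk. Both upper bounds come from the transcendental Newton maps which appear as $d\to\infty$ in logarithmic coordinates along the unit circle.
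\end{abstract}

\section{Introduction}

Newton's method for a complex polynomial $p$ of degree $d\geq 2$ consists in iterating the rational map $N_p(z):=z-\frac{p(z)}{p'(z)}$ on the Riemann sphere $\hCC$. Its finite fixed points are the roots of $p$, and a root of multiplicity $m$ is attracting with multiplier $1-\frac1m$. The remaining fixed point is $\infty$, which is repelling with multiplier $\mu:=\frac{d}{d-1}$. We denote by $B_p$ the \textit{convergence set}, i.e.\ the open and completely invariant set of points whose orbit tends to a root. The component of $B_p$ containing a given root is its \textit{immediate basin}.

The complement of $B_p$ may have interior, since $N_p$ may have attracting cycles of period greater than one, as happens for $z^3-2z+2$ (see \cite{CGS}). There are at most $d-2$ such cycles, and Hurley \cite{Hurley} showed that this number is attained. By a theorem of McMullen \cite{McMullen}, no purely iterative rational algorithm is generally convergent when $d\geq4$. It is therefore natural to ask how likely the method is to succeed, and Smale \cite{Smale} proposed the following way to measure it. We write $|E|$ for the area of $E\subset\CC$, and set $\DD_R:=\{|z|<R\}$ and $\Ann(r,R):=\{r<|z|<R\}$.

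\begin{definition}[Smale's class and worst-case area]
Denote by $\mathcal P_d$ the set of polynomials $p(z)=z^d+a_{d-1}z^{d-1}+\dots+a_0$ with $|a_k|\leq1$ for all $k$. For $R>0$, let
\begin{equation}
A_d(R):=\inf_{p\in\mathcal P_d}\frac{|B_p\cap\DD_R|}{|\DD_R|},\qquad\text{and}\qquad A_d:=A_d(2).
\end{equation}
\end{definition}

Every polynomial can be brought into $\mathcal P_d$ by scaling, and its roots then lie in $\DD_2$. Smale conjectured that $A_d>0$ and raised the problem of estimating $A_d$ as a function of $d$. Friedman \cite{Friedman} settled the conjecture by proving
\begin{equation}\label{eq:Friedman}
A_d\geq d^{-c\,d^2\log d}
\end{equation}
for an absolute constant $c$. (He works with roots in the unit disk, and notes that his conclusions hold for Smale's definition as well.) We know of no better bound for $A_d$ in the literature.

Much more is known far away from the roots. Przytycki \cite{Przytycki} proved that immediate basins are simply connected and unbounded. Their widths near $\infty$ were estimated by Manning \cite{Manning} and Sutherland \cite{Sutherland}. Hubbard, Schleicher and Sutherland \cite{HSS} computed the moduli of their \textit{channels} to $\infty$, and Bollob\'as, Lackmann and Schleicher \cite{BLS} converted these moduli into areas. It follows from these works that $B_p$ occupies a definite proportion of any large annulus surrounding the roots. Their estimates are made outside a disk containing all the roots, whereas the roots of $p\in\mathcal P_d$ may come arbitrarily close to $\partial\DD_2$. Our first step is to carry this information into the region where the roots lie.

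By Koenigs' theorem (see \cite[\S8]{Milnor}), the limit
\begin{equation}\label{eq:Koenigs}
\Lambda_p(z):=\lim_{n\to\infty}N_p^n(\mu^nz)
\end{equation}
is meromorphic in $\hCC\setminus\{0\}$, is conformal near $\infty=\Lambda_p(\infty)$, and satisfies $\Lambda_p(z/\mu)=N_p(\Lambda_p(z))$. Hence the set $E_p:=\Lambda_p^{-1}(B_p)$ is invariant under multiplication by $\mu^{\pm1}$.

\begin{definition}[Density at infinity]
Endow the torus $\CC^*/\mu^{\ZZ}$ with the flat metric $|dz|/|z|$, for which its area is $2\pi\log\mu$. The \textit{density at infinity} $\kappa(p)\in[0,1]$ is the proportion of this area covered by the projection of $E_p$.
\end{definition}

\begin{mainthm}[Area outside the unit disk]\label{thm:A}
Every polynomial $p$ of degree at least $2$ satisfies $\kappa(p)\geq\frac{1}{2\log2}$. Furthermore, for any fixed $1\leq r<R<\infty$,
\begin{equation}\label{eq:equi}
\lim_{d\to\infty}\ \sup_{p\in\mathcal P_d}\left|\frac{|B_p\cap\Ann(r,R)|}{|\Ann(r,R)|}-\kappa(p)\right|=0.
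\end{equation}
\end{mainthm}

The first assertion is obtained by adding up the estimates of \cite{HSS,BLS} over all roots, with some care for the multiple ones. The second gives the lower bound in our answer to Smale's problem, which determines $A_d(R)$ asymptotically up to a factor smaller than $2\log 2<1.39$.

\begin{mainthm}[Smale's area problem]\label{thm:B}
There is an absolute constant $c_0>0$ such that, for every $R\geq1$,
\begin{equation}\label{eq:B}
\frac{1}{2\log2}\Big(1-\frac1{R^2}\Big)\leq\liminf_{d\to\infty}A_d(R)\leq\limsup_{d\to\infty}A_d(R)\leq(1-c_0)\Big(1-\frac1{R^2}\Big).
\end{equation}
If $R<1$, then $A_d(R)=0$ for all large $d$. In particular, $\inf_dA_d>0$, and $0.54<A_d<0.75$ for all large $d$.
\end{mainthm}

Observe that the upper bound combines two kinds of failure. The method may fail on almost all of the unit disk and, for the same polynomial, on a proportion of the exterior which does not shrink as the degree grows. The polynomials that show this are explicit and have five terms. One might expect such behavior to be exceptional, but the second kind of failure turns out to be the rule.

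\begin{definition}[Random polynomials]\label{def:random}
A probability measure $\nu$ on $\CC$ is \textit{admissible} if it is invariant under rotations and has a bounded density and a finite second moment. A \textit{random polynomial of law $\nu$} is a monic polynomial of degree $d$ whose other coefficients are independent with law $\nu$.
\end{definition}

The uniform measure on the unit disk gives the normalized Lebesgue measure on $\mathcal P_d$ used by Smale. Centered complex Gaussians are also admissible.

\begin{mainthm}[Attracting cycles of random polynomials]\label{thm:C}
Let $\nu$ be admissible and $n\geq2$. There is $c_n=c_n(\nu)>0$ such that, with probability tending to $1$ as $d\to\infty$, the Newton map of a random polynomial of law $\nu$ has at least $c_nd$ attracting cycles of exact period $n$, and their basins cover an area at least $c_n$ of $\Ann(1,2)$.
\end{mainthm}

Thus a typical polynomial has, up to a constant factor, as many attracting cycles as Hurley's extremal examples. In terms of the algorithm this reads as follows.

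\begin{maincor}[Probability of failure]\label{cor:D}
There is an absolute constant $c>0$ with the following property. Let $p$ be uniformly distributed in $\mathcal P_d$, and let $z_0$ be chosen independently of $p$ according to a fixed probability density on $\{|z|>1\}$. Then
\[
c\leq\liminf_{d\to\infty}\PP(z_0\notin B_p)\leq\limsup_{d\to\infty}\PP(z_0\notin B_p)\leq1-\frac1{2\log2}<0.279.
\]
\end{maincor}

To find points of failure we write $z=e^{i\theta+w/d}$ and let $d\to\infty$, so that $N_p$ turns into the Newton map of an entire function of $w$. For Theorem~\ref{thm:B} this function is periodic, and its Newton map has a chain of wandering domains of the kind obtained by Herman's lifting method \cite{Herman}. That method was applied to Newton maps by Buff and R\"uckert \cite{BR} and, for functions with zeros, by Florido and Fagella \cite{FF}. For Theorem~\ref{thm:C} the limit is a Gaussian entire function. In both cases we obtain about $d$ disks of area about $d^{-2}$ on which the method fails, which by itself is negligible. The main point is that each of them can be pulled back about $d$ times with bounded distortion.

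\medskip
\noindent\textbf{Outline of the paper.} In \S\ref{sec:2} we estimate $\kappa(p)$ and compare $\Lambda_p$ with the identity, which proves Theorem~\ref{thm:A}. The logarithmic charts and the pullback argument (Proposition~\ref{prop:area}) occupy \S\ref{sec:3}. They are applied in \S\ref{sec:4} to a periodic model, giving Theorem~\ref{thm:B}, and in \S\ref{sec:5} to random polynomials, giving Theorem~\ref{thm:C} and Corollary~\ref{cor:D}. Throughout, $D(w,r)$ is the open disk of center $w$ and radius $r$, and $\DD:=\DD_1$.

\section{The density at infinity and Proof of Thm.~\ref{thm:A}}\label{sec:2}

\subsection{Channels}

The use of the fixed point formula in the next proof is taken from \cite[\S4]{HSS}, and the length--area argument from \cite[\S4]{BLS}. We give the details because we need each root to contribute in proportion to its multiplicity.

\begin{proposition}[Total area of the channels]\label{prop:channels}
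If $p$ has degree $d\geq2$, then $\kappa(p)\geq\frac1{2\log2}$.
\end{proposition}

\begin{proof}
If $p$ has only one root, then $N_p$ is affine and $\kappa(p)=1$, so assume that $\deg N_p\geq2$. Let $\alpha$ be a root of multiplicity $m$. Its immediate basin $U$ is simply connected \cite{Przytycki} and contains a critical point. Hence a Riemann map $\varphi:\DD\to U$ with $\varphi(0)=\alpha$ conjugates $N_p$ to a Blaschke product $b$ of degree $k+1\geq2$. The fixed points of $b$ are $0$ and $\infty$, both of multiplier $1-\frac1m$, and $k$ points on $\partial\DD$ with real multipliers $\lambda_1,\dots,\lambda_k>1$. The fixed point formula \cite[\S12]{Milnor} gives
\[
\sum_{i=1}^kx_i=2m-1,\qquad\text{where}\quad x_i:=\frac1{\lambda_i-1}.
\]
Since $x\mapsto x\log(1+\frac1x)$ is increasing, $x_i\log\lambda_i\leq(2m-1)\log\frac{2m}{2m-1}$. Using also $(1-\frac1{2m})^m\geq\frac12$, we get
\begin{equation}\label{eq:moduli}
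\sum_{i=1}^k\frac1{\log\lambda_i}\geq\frac1{\log\frac{2m}{2m-1}}\geq\frac m{\log2}.
\end{equation}

Let $\beta\in\partial\DD$ be one of these fixed points and $\lambda$ its multiplier. The linearizer $\Phi$ defined by $\Phi(\lambda t)=b(\Phi(t))$, $\Phi(0)=\beta$ and $\Phi'(0)=i\beta$ maps the upper half-plane $\HH$ into $\DD$, by symmetry. Thus $H:=\varphi\circ\Phi:\HH\to U$ satisfies $H(\lambda t)=N_p(H(t))$. The functions $t\mapsto H(\lambda^{-n}t)$ form a normal family. Any limit function as $n\to\infty$ takes values in $\partial U$, so it is constant, and this constant is fixed by $N_p$. Hence $H(\lambda^{-n}t)\to\infty$ locally uniformly. If $\psi$ is the local inverse of $\Lambda_p$ at $\infty$, then
\[
\Gamma(t):=\mu^{-n}\psi\big(H(\lambda^{-n}t)\big)
\]
is independent of $n$ for large $n$. It defines a holomorphic map $\Gamma:\HH\to E_p$ with $\Lambda_p\circ\Gamma=H$ and $\Gamma(\lambda t)=\Gamma(t)/\mu$.

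Suppose that $\widetilde\Gamma$ is built in the same way from a root $\tilde\alpha$ and a fixed point $\tilde\beta$, and that $\Gamma(t)=\widetilde\Gamma(\tilde t)$. Then $H(\lambda^{-n}t)=\widetilde H(\tilde\lambda^{-n}\tilde t)$ for all large $n$. This forces $\alpha=\tilde\alpha$, then $\beta=\tilde\beta$ by letting $n\to\infty$, and finally $t=\tilde t$, as $\Phi$ is injective near $0$. Therefore the maps $\Gamma$ send the half-annuli $\{t\in\HH:1\leq|t|<\lambda\}$ injectively onto disjoint subsets of the torus $\CC^*/\mu^\ZZ$.

For $0<\vartheta<\pi$, the Cauchy--Schwarz inequality gives
\[
(\log\mu)^2\leq\Big(\int_1^\lambda\Big|\frac{\Gamma'}{\Gamma}(se^{i\vartheta})\Big|\,ds\Big)^2\leq\log\lambda\int_1^\lambda\Big|\frac{\Gamma'}{\Gamma}(se^{i\vartheta})\Big|^2s\,ds.
\]
Integrating in $\vartheta$, the subset of the torus associated to $\beta$ has area at least $\pi(\log\mu)^2/\log\lambda$. We add over all $\beta$ and $\alpha$ by means of \eqref{eq:moduli}, and divide by $2\pi\log\mu$, to obtain $\kappa(p)\geq\frac{d\log\mu}{2\log2}$. Since $d\log\mu\geq1$, we are done.
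\end{proof}

\subsection{The linearizer in large degree}

For a monic polynomial $p$ of degree $d$, set
\[
q_p(z):=z^{-d}p(z)=1+a_{d-1}z^{-1}+\dots+a_0z^{-d}.
\]
If $p\in\mathcal P_d$, then $|q_p(z)|\leq\frac{|z|}{|z|-1}$ for $|z|>1$. Hence these functions form a normal family in $\hCC\setminus\overline\DD$, even as $d$ varies, and every limit function equals $1$ at $\infty$.

\begin{lemma}[Convergence to the identity]\label{lem:identity}
Let $p_d\in\mathcal P_d$ for a sequence of degrees $d\to\infty$, and suppose that $q_{p_d}\to q$ locally uniformly in $\hCC\setminus\overline\DD$. Then
\[
\Omega:=\{z\in\CC\setminus\overline\DD:\ q(tz)\neq0\text{ for all }t\geq1\}
\]
is open and of full measure in $\CC\setminus\overline\DD$, and $\Lambda_{p_d}(z)\to z$ locally uniformly in $\Omega$.
\end{lemma}

\begin{proof}
The set $\Omega$ is open because $q(\infty)=1$, and it omits only countably many radial segments. Given a compact set $K\subset\Omega$, choose $0<\delta<\frac12$ such that the compact set
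\[
K':=\{tz(1+s):z\in K,\ t\geq1,\ |s|\leq\delta\}\cup\{\infty\}
\]
lies in $\hCC\setminus\overline\DD$ and contains no zero of $q$. Write $p=p_d$ and $v(z):=-zq_p'(z)/q_p(z)$. For large $d$, the functions $zv(z)$ are uniformly bounded on $K'$. As $zp'/p=d-v$, we have on $K'$ that
\[
N_p(z)=\frac z\mu\big(1+\epsilon(z)\big),\qquad\text{where}\quad|\epsilon(z)|=\Big|\frac{v(z)}{(d-1)(d-v(z))}\Big|\leq\frac C{d^2|z|},
\]
with $C$ independent of $d$. For $z\in K$ and $0\leq j\leq n$, write $N_p^j(\mu^nz)=\mu^{n-j}z(1+s_j)$, so that $s_0=0$. If $|s_i|\leq\delta$ for all $i<j$, then
\[
|s_j|\leq\exp\Big(\frac{2C}{d^2}\sum_{l\geq1}\mu^{-l}\Big)-1\leq e^{2C/d}-1,
\]
which is less than $\delta$ for large $d$. By induction this bound holds for $j=n$. Letting $n\to\infty$ in \eqref{eq:Koenigs}, we get $|\Lambda_p(z)/z-1|\leq e^{2C/d}-1$ on $K$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:A}}]
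The first assertion is Proposition~\ref{prop:channels}. By normality, it is enough to prove \eqref{eq:equi} along a sequence $p=p_d$ as in Lemma~\ref{lem:identity}. Let $\chi$ be continuous with compact support in a disk $D$ such that $\overline D\subset\Omega$. For large $d$, the map $\Lambda_p$ is injective on $D$, and $\Lambda_p(D)$ contains the support of $\chi$. Hence
\[
\int_{B_p}\chi=\int_{E_p\cap D}(\chi\circ\Lambda_p)\,|\Lambda_p'|^2=\int_{E_p}\chi+o(1).
\]
Finite sums of such functions are dense in $L^1(\CC\setminus\overline\DD)$, and so $|B_p\cap\Ann(r,R)|-|E_p\cap\Ann(r,R)|\to0$. On the other hand, each $\Ann(s,\mu s)$ is a fundamental domain of the torus, so the proportion of its Euclidean area covered by $E_p$ lies between $\mu^{-2}\kappa(p)$ and $\mu^2\kappa(p)$. Up to a set of area $O(1/d)$, the annulus $\Ann(r,R)$ is a disjoint union of such annuli. As $\mu\to1$, the result follows.
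\end{proof}

\section{Pulling back disks from the unit circle}\label{sec:3}

\subsection{Logarithmic charts}

Denote by $\mathcal H$ the space of entire functions with the (metrizable) topology of locally uniform convergence, and by $\Log$ the principal logarithm. The degree $d$ being understood, let $e_\theta(w):=e^{i\theta+w/d}$ for $\theta\in\RR/2\pi\ZZ$.

\begin{definition}[Local Newton maps]
For $G\in\mathcal H$ and an integer $d\geq2$, define
\[
f_{G,d}(w):=w+d\Log\Big(1-\frac{G(w)}{d\,(G(w)+G'(w))}\Big),\qquad f_{G,\infty}(w):=w-\frac{G(w)}{G(w)+G'(w)},
\]
on the open sets $\{|G|<d\,|G+G'|\}$ and $\{G+G'\neq0\}$, respectively. Whenever we write $f^l(K)\subset O$ for one of these maps, it is understood that $f^l$ is defined on $K$.
\end{definition}

Notice that $f_{G,\infty}$ is the Newton map of $e^wG(w)$. If $G$ is a non-zero constant multiple of $q_p\circ e_\theta$, then $zp'(z)/p(z)=d\,(1+G'(w)/G(w))$ at $z=e_\theta(w)$, and therefore
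\begin{equation}\label{eq:semi}
N_p\circ e_\theta=e_\theta\circ f_{G,d}.
\end{equation}
Since $d\Log(1-y/d)\to-y$ locally uniformly as $d\to\infty$, the following lemma is immediate by induction on $l$.

\begin{lemma}[Persistence]\label{lem:persist}
Let $K\subset\CC$ be compact and $O\subset\CC$ open, and suppose that $f_{G,\infty}^l(K)\subset O$. Then there are a neighborhood $\mathcal N$ of $G$ in $\mathcal H$ and a number $d_0$ such that $f_{\widetilde G,d}^l(K)\subset O$ for all $\widetilde G\in\mathcal N$ and $d\geq d_0$.
\end{lemma}

Where $G'/G$ is small, these maps are close to the translation by $-1$. We cannot ask for this in a whole half-plane, because a random polynomial has roots at all scales outside the unit circle. A parabolic region is enough.

\begin{definition}[Tame functions]
For $1\leq X\leq Y\leq\infty$ with $X$ finite, let
\[
T(X,Y):=\big\{X\leq\re w\leq Y,\ |\im w|\leq\sqrt{\re w}\big\},\qquad C(X):=\big\{\re w>2X,\ |\im w|<\tfrac14\sqrt{\re w}\big\}.
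\]
We say that $G\in\mathcal H$ is \textit{tame} on $T(X,Y)$ if $|G'(w)|<(\re w)^{-3/4}\,|G(w)|$ for all $w\in T(X,Y)$.
\end{definition}

\begin{lemma}[Backward orbits]\label{lem:back}
There is an absolute constant $X_0$ with the following property. Let $X_0\leq X\leq d\leq\infty$, and let $G$ be tame on $T(X,d)$. Then $f:=f_{G,d}$ has a holomorphic right inverse $g$ on
\[
T':=\big\{2X<\re w<0.9\,d,\ |\im w|<\tfrac12\sqrt{\re w}\big\}.
\]
Moreover, if $w\in C(X)$ and $\re w+2n<0.9\,d$, then $w_j:=g^j(w)$ lies in $T'$ for $0\leq j\leq n$, and
\begin{enumerate}[label=(\roman*)]
\item $\frac12\leq\re w_{j+1}-\re w_j\leq2$ for $0\leq j<n$;
\item $|\im w_n-\im w|\leq24\,(\re w_n)^{1/4}$;
\item $|(g^n)'(w)-1|\leq\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
All inequalities below hold once $X_0$ is large enough. With $u:=G'/G$, we have $f(w)=w-\tau+\varepsilon(w)$ on $T(X,d)$, where
\[
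\tau:=d\log\frac d{d-1},\qquad\varepsilon:=d\Log\Big(1+\frac u{(d-1)(1+u)}\Big)
\]
if $d<\infty$, while $\tau:=1$ and $\varepsilon:=\frac u{1+u}$ if $d=\infty$. In both cases $1\leq\tau\leq\frac32$ and $|\varepsilon|\leq2|u|$.

Let $w\in T'$ and $x:=\re w$. The disk $D(w,\sqrt x/4)$ lies in $T(X,d)$, and $|\varepsilon|\leq3x^{-3/4}$ on it. By Cauchy's estimate, $|\varepsilon'|\leq24x^{-5/4}$ on $D(w,\sqrt x/8)$. Hence $\zeta\mapsto w+\tau-\varepsilon(\zeta)$ is a contraction of $\overline{D(w+\tau,1)}$ into its interior. Its fixed point $g(w)$ depends holomorphically on $w$ and satisfies $f(g(w))=w$, as well as
\begin{equation}\label{eq:g}
|g(w)-w-\tau|\leq3x^{-3/4},\qquad|g'(w)-1|\leq25x^{-5/4}.
\end{equation}

We now argue by induction on $n$. Assume that $w_0,\dots,w_{n-1}\in T'$, and put $x_j:=\re w_j$. Then (i) follows from \eqref{eq:g}. Comparing with integrals over the disjoint intervals $(x_j-\frac12,x_j)$, we obtain
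\[
\sum_{j<n}x_j^{-3/4}\leq8x_n^{1/4},\qquad\sum_{j<n}x_j^{-5/4}\leq8X^{-1/4}.
\]
The first sum gives (ii). Thus $|\im w_n|<\frac14\sqrt{x_0}+24x_n^{1/4}<\frac12\sqrt{x_n}$, and $w_n\in T'$. The second gives $|(g^n)'(w)-1|\leq\exp(200X^{-1/4})-1\leq\frac12$.
\end{proof}

\subsection{From small disks to definite area}

The region $C(X)$ plays the role of a repelling petal for $f_{G,\infty}$. As in the rational case, its forward images are dense.

\begin{lemma}[Every open set is reached]\label{lem:reach}
Let $X\geq X_0$, let $G$ be tame on $T(X,\infty)$, and let $O\subset\CC$ be open and non-empty. Then there are a closed disk $\Delta\subset C(X)$ and $l\geq0$ such that $f_{G,\infty}^l(\Delta)\subset O$.
\end{lemma}

\begin{proof}
Write $f:=f_{G,\infty}$. By continuity, it suffices to find one point of $C(X)$ with an iterate in $O$. Suppose that there is none, and take $D(\zeta,s)\subset O$. Let $w_0:=3X$, $w_n:=g^n(w_0)$ and $r_n:=(\re w_n)^{1/4}$. By Lemma~\ref{lem:back}, $r_n\to\infty$, the disk $D_n:=D(w_n,r_n)$ lies in $C(X)$ for large $n$, and $|(f^n)'(w_n)|\geq\frac23$.

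The map $f$ is non-constant and defined outside a discrete set, so $f^n$ is defined outside a closed countable set. Off this set, $h_n:=1/(f^n-\zeta)$ is holomorphic in $D_n$ and bounded by $1/s$. Closed countable sets are removable for bounded holomorphic functions, and Cauchy's estimate gives $|h_n'(w_n)|\leq1/(sr_n)\to0$. This contradicts
\[
|h_n'(w_n)|=\frac{|(f^n)'(w_n)|}{|w_0-\zeta|^2}\geq\frac2{3\,|w_0-\zeta|^2}.\qedhere
\]
\end{proof}

\begin{proposition}[Area of the pullbacks]\label{prop:area}
Let $X\geq X_0$, let $\Delta\subset C(X)$ be a closed disk of radius $\rho<\frac14$, and let $p$ be monic of degree $d>10\max_\Delta\re w$. Let $W$ be a measurable set with $N_p^{-1}(W)\subset W$, and $\Theta\subset\RR/2\pi\ZZ$ a set of angles at mutual distance at least $1/d$. Suppose that, for every $\theta\in\Theta$, the function $q_p\circ e_\theta$ is tame on $T(X,d)$ and $e_\theta(\Delta)\subset W$. Then
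\[
|W\cap\Ann(1,2)|\geq\frac{\pi\rho^2}{16}\cdot\frac{\#\Theta}d.
\]
\end{proposition}

\begin{proof}
Let $g_\theta$ be the inverse branch given by Lemma~\ref{lem:back} for $q_p\circ e_\theta$, and consider
\[
\Delta_{\theta,n}:=e_\theta\big(g_\theta^n(\Delta)\big),\qquad\theta\in\Theta,\quad0\leq n\leq d/4.
\]
On $g_\theta^n(\Delta)$ we have $0<\re w<0.6\,d<d\log2$, so these sets lie in $\Ann(1,2)$. By \eqref{eq:semi}, $N_p$ maps $\Delta_{\theta,n}$ onto $\Delta_{\theta,n-1}$ for $n\geq1$, so they also lie in $W$. By Lemma~\ref{lem:back}(iii) and the convexity of $\Delta$, the map $g_\theta^n$ is injective on $\Delta$, with derivative at least $\frac12$ in modulus. Furthermore, $e_\theta$ is injective on $T(X,d)$, with $|e_\theta'|\geq1/d$. Hence $|\Delta_{\theta,n}|\geq\pi\rho^2/(4d^2)$.

There are at least $\frac d4\#\Theta$ of these sets, and it remains to see that they are disjoint. If $\Delta_{\theta,n}$ meets $\Delta_{\theta',n'}$ with $n\geq n'$, then $\Delta_{\theta,n-n'}$ meets $\Delta_{\theta',0}$. Since $|e_\theta(w)|=e^{\re w/d}$, and each application of $g_\theta$ increases the real part by at least $\frac12>2\rho$, comparing moduli gives $n=n'$. Comparing arguments, $\theta$ and $\theta'$ are then at distance at most $2\rho/d$, and so $\theta=\theta'$.
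\end{proof}

\section{A periodic Newton map and Proof of Thm.~\ref{thm:B}}\label{sec:4}

The Newton map of a periodic function commutes with translation by the period. If it moves a critical point by exactly one period, then a small disk around that point is carried along a chain of its translates. Such a point is \textit{pseudoperiodic} in the terminology of \cite{FF}, where this mechanism is developed for Newton maps. We need the following instance of it.

\begin{example}[A critical point moved by one period]\label{ex:model}
Let $\gamma:=\frac{3+4\pi i}{25}$ and
\[
G_*(w):=1-\tfrac45e^{-w/2}+\gamma e^{-w},\qquad F_*(w):=e^wG_*(w)=e^w-\tfrac45e^{w/2}+\gamma.
\]
The function $F_*$ has period $4\pi i$. At $w_*:=-2\log5$ we have $F_*=\frac{4\pi i}{25}$, $F_*'=-\frac1{25}$ and $F_*''=0$. Hence its Newton map $f_*:=f_{G_*,\infty}$ satisfies $f_*(w_*)=w_*+4\pi i$ and $f_*'(w_*)=0$. We fix $0<s<1$ such that the disk $V:=\overline{D(w_*,s)}$ satisfies
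\begin{equation}\label{eq:drift}
f_*(V)\subset D(w_*+4\pi i,s/2).
\end{equation}
\end{example}

We now wrap this chain of disks around the unit circle, and add a tiny linear term that sends most of the unit disk into the chain.

\begin{proposition}[Polynomials with a small convergence set]\label{prop:bad}
For large $d$, let $m:=\lfloor(d-\sqrt d)/2\rfloor$, $k:=d-2m$, $\eta:=\exp(-d^{1/4})$, $a:=25^{-1/d}$, and
\[
p_d(z):=z^k\Big(z^{2m}-\frac45z^m+\gamma\Big)+\eta\,(z-a).
\]
Then $p_d\in\mathcal P_d$, and
\begin{enumerate}[label=(\roman*)]
\item $\limsup_{d\to\infty}\kappa(p_d)\leq1-c_0$ for some $c_0>0$;
\item for every $r<1$, the disk $\DD_r$ is disjoint from $B_{p_d}$ if $d$ is large enough.
\end{enumerate}
\end{proposition}

\begin{proof}
As $|\gamma|<1$, we have $p:=p_d\in\mathcal P_d$. For $j\in\ZZ/m\ZZ$, put $\theta_j:=2\pi j/m$ and $G_j:=q_p\circ e_{\theta_j}$. With $z=e_{\theta_j}(w)$,
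\[
G_j(w)=1-\tfrac45e^{-mw/d}+\gamma e^{-2mw/d}+\eta\,(z^{1-d}-az^{-d}).
\]
Since $m/d\to\frac12$ and $\eta\to0$, we have $G_j\to G_*$ in $\mathcal H$, uniformly in $j$. Moreover, once $m\geq d/3$, both $|G_j-1|$ and $|G_j'|$ are at most $4e^{-\re w/3}$ for $\re w\geq0$, and the same holds for $G_*$. So there is $X\geq X_0$, independent of $d$, such that all these functions are tame on $T(X,\infty)$.

Let $V_j:=e_{\theta_j}(V)$; these compact sets are pairwise disjoint. Notice that $e_{\theta_j}(w+2\pi id/m)=e_{\theta_{j+1}}(w)$ and $2\pi d/m\to4\pi$. Hence \eqref{eq:drift}, Lemma~\ref{lem:persist} and \eqref{eq:semi} give $N_p(V_j)\subset V_{j+1}$ for all $j$, when $d$ is large. An orbit which visits these sets cyclically does not converge, so they lie in the completely invariant set $W:=\hCC\setminus B_p$.

To prove (i), use Lemma~\ref{lem:reach} to find $l\geq0$ and a closed disk $\Delta\subset C(X)$, of radius $\rho<\frac14$, such that $f_*^l(\Delta)\subset\operatorname{int}V$. By Lemma~\ref{lem:persist}, $N_p^l(e_{\theta_j}(\Delta))\subset V_j$ for large $d$ and all $j$, and thus $e_{\theta_j}(\Delta)\subset W$. Proposition~\ref{prop:area} yields $|W\cap\Ann(1,2)|\geq\pi\rho^2/48$. By Theorem~\ref{thm:A}, assertion (i) holds with $c_0:=\rho^2/144$.

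To prove (ii), write $p(z)=h(z)+\eta(z-a)$, so that
\[
N_p(z)-a=\frac{(z-a)h'(z)-h(z)}{h'(z)+\eta}.
\]
On $\DD_r$, both $|h|$ and $|h'|$ are at most $3d\,r^{k-1}$, which is $o(\eta/d)$ because $k\geq\sqrt d$. Hence $N_p-a=o(1/d)$ uniformly on $\DD_r$. Since $a=e_0(w_*)$, the set $V_0$ contains $D(a,\frac s{2d})$ for large $d$. Therefore $N_p(\DD_r)\subset V_0\subset W$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:B}}]
For $R>1$, the annulus $\Ann(1,R)$ takes up the proportion $1-R^{-2}$ of $\DD_R$, so the lower bound in \eqref{eq:B} follows from Theorem~\ref{thm:A}. Proposition~\ref{prop:bad}(ii) gives the statement for $R<1$, and also $|B_{p_d}\cap\DD|\to0$, which covers $R=1$. For $R>1$, it follows from Theorem~\ref{thm:A} that
\[
A_d(R)\leq\frac{|B_{p_d}\cap\DD_R|}{|\DD_R|}=\kappa(p_d)\Big(1-\frac1{R^2}\Big)+o(1),
\]
and Proposition~\ref{prop:bad}(i) gives the upper bound. Taking $R=2$ we get $0.54<A_d<0.75$ for large $d$. Each of the finitely many remaining $A_d$ is positive by Friedman's theorem \eqref{eq:Friedman}, so $\inf_dA_d>0$.
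\end{proof}

\section{Random polynomials and Proof of Thm.~\ref{thm:C}}\label{sec:5}

In this section $p$ is a random polynomial of admissible law $\nu$, and $\sigma^2:=\EE|a_0|^2$. Constants may depend on $\nu$. We study the random entire functions
\begin{equation}\label{eq:Gd}
G_{d,\theta}(w):=\frac{q_p(e_\theta(w))}{\sigma\sqrt d}=\frac1{\sigma\sqrt d}\Big(1+\sum_{k=1}^da_{d-k}\,e^{-ik\theta}e^{-kw/d}\Big),
\end{equation}
whose law does not depend on $\theta$.

\subsection{The Gaussian limit}

For $\phi\in L^2[0,1]$, write $\widehat\phi(w):=\int_0^1\phi(t)e^{-tw}dt$. Given an orthonormal basis $(\phi_j)$ and independent standard complex Gaussians $(\xi_j)$, the series $\mathcal G:=\sum_j\xi_j\widehat\phi_j$ converges in $\mathcal H$ almost surely, and
\[
\EE\,\mathcal G(w)\overline{\mathcal G(v)}=\int_0^1e^{-t(w+\overline v)}dt.
\]
Gaussian limits of this kind are classical in the study of random roots near the unit circle (see e.g.\ \cite{IZ,IKM}). We record the two properties that we use.

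\begin{lemma}[Frequency of local patterns]\label{lem:freq}
Let $\mathcal O\subset\mathcal H$ be open and non-empty. Then $\PP(\mathcal G\in\mathcal O)>0$. Furthermore, if $\delta<\PP(\mathcal G\in\mathcal O)$, then with probability tending to $1$ as $d\to\infty$, at least $\delta d$ of the angles $\theta=2\pi j/d$, $0\leq j<d$, satisfy $G_{d,\theta}\in\mathcal O$.
\end{lemma}

\begin{proof}
The closed span of the $\widehat\phi_j$ in $\mathcal H$ contains $e^{-tw}$ for $0\leq t\leq1$. Differentiating in $t$ at $0$, it contains all polynomials, so it is $\mathcal H$. Thus $\mathcal O$ contains a finite sum $\sum_{j\leq J}y_j\widehat\phi_j$. By adding zero coefficients we may take $J$ so large that $\sum_{j>J}\xi_j\widehat\phi_j$ lies in a prescribed neighborhood of $0$ with positive probability. Independently of this, $(\xi_j)_{j\leq J}$ is as close as we wish to $(y_j)_{j\leq J}$ with positive probability. This proves the first claim.

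The second moments $\EE|G_{d,\theta}(w)|^2$ are locally bounded, uniformly in $d$. By the sub-mean value inequality and Montel's theorem, the laws of the $G_{d,\theta}$ are tight in $\mathcal H$. The constant term in \eqref{eq:Gd} tends to $0$, we have $\EE a_k=\EE a_k^2=0$ by rotation invariance, and the Hermitian covariance of $G_{d,\theta}(w)$ and $G_{d,\theta'}(v)$ is
\[
\frac1d\sum_{k=1}^de^{-ik(\theta-\theta')}e^{-k(w+\overline v)/d}.
\]
For $\theta=\theta'$ this is a Riemann sum for the covariance of $\mathcal G$. If $\theta$ and $\theta'$ are at distance at least $d^{-1/2}$, it is $O(d^{-1/2})$ by summation by parts. By Lindeberg's central limit theorem, along any sequence of such distant pairs, $(G_{d,\theta},G_{d,\theta'})$ converges in law to two independent copies of $\mathcal G$.

Choose a continuous $\chi:\mathcal H\to[0,1]$ which vanishes outside $\mathcal O$ and has $\EE\chi(\mathcal G)>\delta$. The mean of $\frac1d\sum_j\chi(G_{d,2\pi j/d})$ tends to $\EE\chi(\mathcal G)$. Its variance tends to $0$, because the covariances of distant pairs tend to $0$ uniformly, and only $O(d^{3/2})$ pairs are not distant. Chebyshev's inequality concludes the proof.
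\end{proof}

\subsection{Tameness at all scales}

Convergence in $\mathcal H$ only controls bounded values of $w$, while Proposition~\ref{prop:area} requires tameness up to $\re w=d$. The next estimate fills this gap. We set $G_{\infty,\theta}:=\mathcal G$.

\begin{lemma}[Probability of tameness]\label{lem:tame}
There is a constant $C$ such that, for all $\theta$ and all $1\leq Y\leq d\leq\infty$ with $Y$ finite,
\[
\PP\big(G_{d,\theta}\text{ is not tame on }T(Y,d)\big)\leq C\,Y^{-1/12}.
\]
In particular, almost surely $\mathcal G$ is tame on $T(X,\infty)$ for some $X$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is large. Write $G:=G_{d,\theta}$. The set $T(Y,d)$ is covered by the rectangles
\[
Q_x:=\{x\leq\re w\leq2x,\ |\im w|\leq\sqrt{2x}\},\qquad x=2^jY\leq d,\quad j\geq0.
\]
So it suffices to show that $|G'/G|\leq\frac12x^{-3/4}$ on $Q_x$, except with probability $Cx^{-1/12}$.

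We first bound $G'$ from above. If $\re w\geq x/2$, then $\EE|G'(w)|^2\leq d^{-3}\sum_{k\geq1}k^2e^{-kx/d}\leq Cx^{-3}$, and the same bound holds for $d=\infty$. The $\frac x2$-neighborhood of $Q_x$ has area $O(x^2)$, so the sub-mean value inequality on disks of radius $\frac x2$ gives $\EE\max_{Q_x}|G'|^2\leq Cx^{-3}$. Hence, except with probability $Cx^{-1/6}$,
\begin{equation}\label{eq:upper}
\max_{Q_x}|G'|\leq x^{-17/12}.
\end{equation}

Next we claim that, for real $t\in[x,2x]$, the variable $G(t)$ has density at most $Cx$. For $d=\infty$ it is a complex Gaussian of variance $\frac{1-e^{-2t}}{2t}$, and the claim is clear. For $d<\infty$, let $\widehat\nu$ be the characteristic function of $\nu$. It is radial, and it lies in $L^2(\CC)$ because the density of $\nu$ is bounded. Moreover, $|\widehat\nu(\xi)|\leq e^{-c|\xi|^2}$ for $|\xi|\leq1$, and $\sup_{|\xi|\geq1}|\widehat\nu|<1$. Therefore $\int|\widehat\nu|^M\leq C/M$ for all $M\geq2$. Take $M:=\lceil d/x\rceil+1$, so that $2\leq M\leq3d/x\leq d$, and $e^{-kt/d}\geq e^{-6}$ for $k\leq M$. By Fourier inversion and H\"older's inequality, the density of $\sum_{k=1}^Ma_{d-k}e^{-ik\theta}e^{-kt/d}$ is at most
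\[
C\int_\CC\prod_{k=1}^M|\widehat\nu(e^{-kt/d}\xi)|\leq Ce^{12}\int_\CC|\widehat\nu|^M\leq\frac{C'}M.
\]
Adding the remaining independent terms does not increase this bound, and dividing by $\sigma\sqrt d$ multiplies it by $\sigma^2d$. Since $d/M\leq x$, the claim follows.

Choose $O(x^{1/4})$ points $t\in[x,2x]$ such that every point of $Q_x$ is within distance $x^{3/4}$ of one of them. By the claim, $|G(t)|\geq3x^{-2/3}$ at all these points, except with probability $Cx^{1/4}\cdot x\cdot x^{-4/3}=Cx^{-1/12}$. If \eqref{eq:upper} holds too, then on $Q_x$
\[
|G|\geq3x^{-2/3}-x^{3/4}x^{-17/12}=2x^{-2/3},\qquad\text{and so}\qquad|G'/G|\leq\tfrac12x^{-3/4}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:C}}]
We start by prescribing a cycle through Hermite interpolation (compare \cite{CC}). Let $P$ be a polynomial with $P'(j)=1$ and $P''(j)=0$ for $0\leq j<n$, with $P(j)=-1$ for $0\leq j<n-1$, and with $P(n-1)=n-1$. Then $0\mapsto1\mapsto\dots\mapsto n-1\mapsto0$ is a superattracting cycle of $N_P=f_{G_0,\infty}$, where $G_0(w):=e^{-w}P(w)$. Hence there is a closed disk $V\subset D(0,\frac12)$, centered at $0$, such that $f=f_{G_0,\infty}$ satisfies
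\begin{equation}\label{eq:trap}
f^j(V)\subset D(j,\tfrac12)\quad\text{for }0<j<n,\qquad f^n(V)\subset\operatorname{int}V.
\end{equation}
This is an open condition on $G_0$, so by Lemma~\ref{lem:freq} it holds for $f=f_{\mathcal G,\infty}$ with positive probability. By Lemmas~\ref{lem:tame} and~\ref{lem:reach}, almost surely there are integers $X\geq X_0$ and $l\geq0$, and a closed disk $\Delta\subset C(X)$ with rational center and rational radius $\rho<\frac14$, such that $\mathcal G$ is tame on $T(X,\infty)$ and
\begin{equation}\label{eq:link}
f^l(\Delta)\subset\operatorname{int}V.
\end{equation}
There are countably many triples $(X,l,\Delta)$. We fix one for which tameness, \eqref{eq:trap} and \eqref{eq:link} hold simultaneously with positive probability.

Let $\mathcal O(d_0)$ be the interior of the set of $G\in\mathcal H$ such that $f_{G,d}$ satisfies \eqref{eq:trap} and \eqref{eq:link} for all $d\geq d_0$. By Lemma~\ref{lem:persist}, the union of these sets contains every $G$ for which $f_{G,\infty}$ satisfies both conditions. Hence we may fix $\mathcal O=\mathcal O(d_0)$ such that
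\[
3\delta:=\PP\big(\mathcal G\in\mathcal O\text{ and }\mathcal G\text{ is tame on }T(X,\infty)\big)>0.
\]
Denote by $\Theta$ the set of angles $\theta=2\pi j/d$ such that $G_{d,\theta}$ lies in $\mathcal O$ and is tame on $T(X,d)$. We claim that
\begin{equation}\label{eq:many}
\lim_{d\to\infty}\PP(\#\Theta\geq\delta d)=1.
\end{equation}
Indeed, fix a finite $Y>X$. The functions in $\mathcal O$ which are tame on the compact set $T(X,Y)$ form an open set, which contains $\mathcal G$ with probability at least $3\delta$. By Lemma~\ref{lem:freq}, with probability tending to $1$ it contains $G_{d,\theta}$ for at least $2\delta d$ of our angles. By Lemma~\ref{lem:tame} and Markov's inequality, tameness on $T(Y,d)$ fails for at most $\delta d$ angles, except with probability $CY^{-1/12}/\delta$. Thus $\liminf_d\PP(\#\Theta\geq\delta d)\geq1-CY^{-1/12}/\delta$. Neither $\Theta$ nor $\delta$ depends on $Y$, so \eqref{eq:many} follows by letting $Y\to\infty$.

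Now let $d$ be large and $\theta\in\Theta$. By \eqref{eq:trap} and the Schwarz lemma, $f_{G_{d,\theta},d}$ has an attracting cycle of exact period $n$, which attracts all of $V$ and lies in the strip $|\im w|<\frac12$. The chart $e_\theta$ is injective on this strip, and its images for different $\theta\in\Theta$ are disjoint. By \eqref{eq:semi}, we obtain $\#\Theta$ distinct attracting cycles of $N_p$ of exact period $n$. The union $W$ of their basins contains $e_\theta(\Delta)$ for all $\theta\in\Theta$, due to \eqref{eq:link}. If $\#\Theta\geq\delta d$, then Proposition~\ref{prop:area} gives $|W\cap\Ann(1,2)|\geq\pi\rho^2\delta/16$. The theorem follows with $c_n:=\pi\rho^2\delta/16<\delta$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:D}}]
Consider $u_d(z):=\PP(z\in B_p)-\EE\kappa(p)$ for $|z|>1$. This function is bounded by $1$. It is radial, since the law of $p$ is invariant under $p(z)\mapsto e^{-id\theta}p(e^{i\theta}z)$. By Theorem~\ref{thm:A}, its integral over any fixed annulus $\Ann(r,R)$ with $r\geq1$ tends to $0$, and hence so does its integral over any sector of such an annulus. The indicator functions of these sectors span a dense subspace of $L^1(\CC\setminus\overline\DD)$, and therefore
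\[
\PP(z_0\notin B_p)=1-\EE\kappa(p)+o(1).
\]
The upper bound now follows from $\kappa(p)\geq\frac1{2\log2}$. Theorems~\ref{thm:A} and~\ref{thm:C} give $\limsup_d\EE\kappa(p)\leq1-\frac{c_2}{3\pi}$, which is the lower bound.
\end{proof}

\begin{remark}[The exact constants]
Our results fix the order of magnitude of $A_d$ and of the typical probability of failure, but we have not shown that either sequence converges. The constants $c_0$ and $c_n$ come from Lemma~\ref{lem:reach}, and we have not made them explicit. Nor do we know whether $\inf_p\kappa(p)$ equals $\frac1{2\log2}$. Equality would require polynomials whose channels are nearly straight and whose convergence set has negligible density outside of them.
\end{remark}

\end{document}
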